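\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\swgt}{swgt}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Covering type and Postnikov sections]{Covering type, category weight and Postnikov sections of small complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $k$-th Postnikov map of a simplicial complex with $N$ vertices factors through a complex of dimension $O(k^2\log^2(k+1)\log^2N)$. The best previous bound was $2^{O(k^2)}\log^2N$. As a consequence, a non-zero product of total category weight $W$, with factors of degree at most $k$, forces $\exp(c\sqrt{W/k}/\log(k+1))$ vertices. We also raise the general lower bound for the covering type from quadratic to nearly cubic in the Lusternik--Schnirelmann category, and we show that the classical Lie groups of rank $n$ need $\exp(n^{1-o(1)})$ vertices. In the other direction, we triangulate $\CC P^n$ and the standard lens spaces of a fixed order with $\exp(O(\sqrt n))$ vertices, which is optimal up to the constant in the exponent.
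\end{abstract}

\maketitle

\section{Introduction}

For a compact polyhedron $X$, let $\Delta(X)$ be the least number of vertices of a simplicial complex homeomorphic to $X$. Replacing homeomorphism by homotopy equivalence gives the \emph{covering type} $\ct(X)\le\Delta(X)$ of Karoubi and Weibel \cite{KW}. Lower bounds for $\Delta(X)$ are usually obtained by showing that a complex with few vertices cannot have a rich cohomology ring.

Arnoux and Marin \cite{AM} found such a bound that is quadratic in the cup-length. Govc, Marzantowicz and Pave\v si\'c proved that $\ct(X)\ge\frac12\cat(X)(\cat(X)+1)$ \cite{GMP1}, and their main theorem in \cite{GMP2} brings in the category weights of the factors of a non-zero product. If the factors have degree at most $k$ and total weight $W$, the resulting estimate is at most of order $kW^2$.

Frick, Hosseini, Myzelev, Narnapatti and Vasileuski \cite{FHMNV} recently obtained the first superpolynomial bounds. Improving the constructions in \cite{AAK,FPP} as well, they proved that $\log\Delta(\RR P^n)$ has order $\sqrt n$. For general spaces they showed that the Postnikov map $K\to P_kK$ of a complex with $N$ vertices factors through dimension $2^{O(k^2)}\log^2N$. This handles classes of bounded degree, but as stated it improves on the trivial bound $N$ only for $k=O(\sqrt{\log N})$.

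Our main result, Theorem \ref{thm:main}, lowers the factor $2^{O(k^2)}$ to $O(k^2\log^2(k+1))$. A factor of order $k$ is unavoidable (Example \ref{ex:join}). In the setting of \cite{GMP2} we obtain
\[
\ct(X)\ge\exp\Big(\frac{c\sqrt{W/k}}{\log(k+1)}\Big)
\]
(Theorem \ref{thm:weighted}), which is superpolynomial in $W$ whenever $k\le W^{1-\eps}$. With no assumption on degrees we get
\[
\ct(X)\ge c\,\frac{\cat(X)^3}{\log^4\cat(X)}
\]
(Theorem \ref{thm:cubic}). For $SU(n)$ and its central quotients the method gives $\exp(n^{1-o(1)})$ vertices. The earlier bounds were cubic in $n$ \cite{GMP1,GMP2} and, for $SU(n)$, $\exp(c\sqrt n)$ \cite{FHMNV}. Finally, we determine the order of $\log\Delta(X)$ for complex projective spaces and lens spaces by constructing small triangulations. For $\CC P^n$ the construction of Datta and Spreer quoted in \cite{FHMNV} has $\exp(O(n\log n))$ vertices.

The idea of bounding Morse indices of an entropy function by a trace estimate is due to \cite{FHMNV}, and Proposition \ref{prop:small} applies it to a function suited to our purpose. The main new step is Proposition \ref{prop:extend}. It says, roughly, that the probability distributions on the vertices for which about $k\log k$ random samples usually span a simplex can be added to $K$ without destroying its $k$-type.

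One would like a bound $\cat(X)\le C(\log\ct(X))^{C}$ for all spaces. We do not prove this. We prove the corresponding statement for flag complexes (Theorem \ref{thm:flag}).

{\bf Outline.} Section \ref{sec:tools} collects what we need on category, Postnikov sections, Morse theory and random sets. Section \ref{sec:estimates} contains the factorization theorem and the general estimates. Section \ref{sec:applications} treats products of spheres, Lie groups, projective and lens spaces, and flag complexes.

\section{Homotopy triangulations and critical points}\label{sec:tools}

Logarithms are natural. The letters $c,C$ denote positive absolute constants, which may change from line to line.

\subsection{Covering type and category weight}

The space $X$ is always connected and homotopy equivalent to a finite complex. Karoubi and Weibel defined $\ct(X)$ by good covers; by the nerve theorem their definition agrees with the one above \cite{GMP1}.

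As in \cite{GMP2}, the \emph{category} $\cat(f)$ of a map $f$ is the least number of open sets covering its domain on each of which $f$ is null-homotopic, and $\cat(X)=\cat(\mathrm{id}_X)$. The \emph{strict category weight} $\swgt(u)$ of a non-zero class $u$ of positive degree is the largest $w$ such that $f^*u=0$ whenever $\cat(f)\le w$ \cite{Rud}. It is homotopy invariant and at least $1$.

\subsection{Postnikov sections}

A \emph{$k$-type} is a connected CW complex whose homotopy groups vanish above degree $k$. The Postnikov map $\eta_k\colon X\to P_kX$ goes to a $k$-type and has $k$-connected homotopy fibre. Every cohomology class of degree at most $k$ lies in the image of $\eta_k^*$. This image is closed under products and cohomology operations.

We use two facts from obstruction theory. Maps from a CW complex to a $k$-type are homotopic if they are homotopic on the $k$-skeleton. If $M$ is obtained from $H$ by attaching cells of dimension at least $k+2$, then every map from $H$ to a $k$-type extends to $M$, uniquely up to homotopy.

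The next lemma is a variant of estimates of Dranishnikov \cite{Dra} and Oprea and Strom \cite{OS}.

\begin{lemma}\label{lem:mix}
Let $\pi\colon E\to B$ be a map of connected CW complexes with $r$-connected homotopy fibre, and let $Y$ be a finite complex of dimension at most $d$. Then every $f\colon Y\to E$ satisfies
\[
\cat(f)\le\cat(\pi f)+\lfloor d/(r+1)\rfloor .
\]
\end{lemma}

\begin{proof}
Cover $Y$ by open sets $U_1,\dots,U_a$ on which $\pi f$ is null-homotopic, where $a=\cat(\pi f)$. We may assume that $Y$ is simplicial and so finely subdivided that the closed star of each vertex $v$ lies in some $U_{i(v)}$. Give a simplex $\sigma$ the colour
\[
|i(\sigma)|+\lfloor\dim\sigma/(r+1)\rfloor ,\qquad\text{where } i(\sigma)=\{i(v):v\in\sigma\}.
\]
There are at most $a+\lfloor d/(r+1)\rfloor$ colours. Each colour class spans a full subcomplex $Z$ of the barycentric subdivision.

Both summands are monotone in $\sigma$, so both are constant along a monochromatic chain. Hence $\dim Z\le r$, and the set $i(\sigma)$ is constant on each component of $Z$. Each component therefore lies in some $U_j$. On it, $f$ factors up to homotopy through the $r$-connected fibre, and so is null-homotopic. The open stars of the vertices of $Z$ form an open set that deformation retracts to $Z$, and these sets cover $Y$.
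\end{proof}

\subsection{Morse theory with constraints}

Let $M$ be a compact subset of an affine space, given by finitely many smooth inequalities $g_i\ge0$. Assume that at each point the differentials of the \emph{active} constraints (those with $g_i=0$) are linearly independent. A point is \emph{critical} for a smooth function $f$ if $df=\sum\mu_i\,dg_i$ there, where the sum runs over the active constraints and all $\mu_i\ge0$. Its \emph{index} is the largest dimension of a subspace of $\bigcap\ker dg_i$ on which the Hessian of $f-\sum\mu_ig_i$ is negative definite. The following is the standard Morse theory of manifolds with corners; see \cite{JJT}.

\begin{lemma}\label{lem:morse}
After adding to $f$ almost any linear function, there are finitely many critical points. For non-critical values $a<b$, the set $\{f\le b\}$ is then obtained from $\{f\le a\}$, up to homotopy equivalence, by attaching one cell for each critical point with value in $(a,b)$. The dimension of the cell is the index of the point.
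\end{lemma}

We also use the fact that a symmetric matrix $T$ has at most $\|T\|^2=\sum T_{uv}^2$ eigenvalues of absolute value at least $1$.

\subsection{Random sets of vertices}

Let $V$ be a finite set and $y\in[0,\infty)^V$. Take independent Poisson variables $n_v$ with means $y_v$, and put $\xi_y=\{v:n_v>0\}$. For $g\colon2^V\to\{0,1\}$ write $\bar g(y)=\EE\,g(\xi_y)$. This is a polynomial in the $e^{-y_v}$, and direct differentiation gives
\begin{equation}\label{eq:der}
\begin{gathered}
\partial_v\bar g=\EE[g(\xi_y\cup\{v\})-g(\xi_y)],\qquad \partial_v^2\bar g=-\partial_v\bar g,\\
y_v\,\partial_v\bar g=\EE[(n_v-y_v)g(\xi_y)].
\end{gathered}
\end{equation}
The inequalities below are standard. The last is a Poisson form of the level-one inequality \cite{Tal}, and its proof follows the entropy method of \cite{IMR}.

\begin{lemma}\label{lem:poisson}
\begin{enumerate}
\item[(a)] $\sum_{u,v}y_uy_v(\partial_u\partial_v\bar g)^2\le\frac12$.
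\item[(b)] If $g$ is increasing, then $\sum_vy_v\,\partial_v\bar g\ge\bar g(1-\bar g)$.
\item[(c)] If $\bar g(y)>0$ and $t_u=\partial_u\bar g/\bar g$, then $\sum_uy_u\min(t_u^2,|t_u|)\le3\log(1/\bar g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Coordinates with $y_v=0$ can be ignored.

(a) The variables $(n_u-y_u)(n_v-y_v)$, for unordered pairs $u\ne v$, and $(n_v-y_v)^2-n_v$ are orthogonal and have mean zero. Their squared norms are $y_uy_v$ and $2y_v^2$. Their inner products with $g(\xi_y)$ are $y_uy_v\partial_u\partial_v\bar g$ and $y_v^2\partial_v^2\bar g$. By Bessel's inequality the sum in (a) is at most twice the variance of $g(\xi_y)$.

(b) Let $\theta_v$ be the probability that $g(\xi_y\cup\{v\})\ne g(\xi_y\setminus\{v\})$, so that $\partial_v\bar g=e^{-y_v}\theta_v$. By the Efron--Stein inequality, the variance $\bar g(1-\bar g)$ is at most $\sum_ve^{-y_v}(1-e^{-y_v})\theta_v\le\sum_vy_v\partial_v\bar g$.

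(c) By \eqref{eq:der}, $r_u=1+t_u$ equals $\EE[n_u\mid g=1]/y_u$. For real numbers $h_u$, Jensen's inequality gives
\[
\sum_uh_ur_uy_u\le\log\EE\big[e^{\sum h_un_u}\mid g=1\big]\le\log(1/\bar g)+\sum_uy_u(e^{h_u}-1).
\]
Letting $h_u\to\log r_u$ yields $\sum_uy_u(r_u\log r_u-r_u+1)\le\log(1/\bar g)$. Finally, $(1+t)\log(1+t)-t\ge\frac13\min(t^2,|t|)$ for $t\ge-1$.
\end{proof}

\section{Estimates of covering type}\label{sec:estimates}

Let $K$ be a connected simplicial complex with vertex set $V$, where $N=|V|\ge2$. We count the empty set as a simplex, and we realize $K$ inside the standard simplex $\Sigma\subset\RR^V$. Put
\[
\Phi(y)=\PP(\xi_y\notin K),\qquad \Omega_m(\tau)=\{x\in\Sigma:\Phi(mx)\le\tau\}.
\]
The function $\Phi$ is increasing in each variable, and $\Omega_m(0)=K$ for every $m>0$. We first show that $K$ can be deformed to low dimension inside $\Omega_m(1/6)$. We then show that this larger set still maps to $P_kK$ when $m$ is a large multiple of $k\log(k+1)$.

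\beg{}in{proposition}\label{prop:small}
Put $\beta=6(\log N+3)$. For any finite set of numbers $m>0$ there are spaces $Y_m$, decreasing in $m$, such that $K\subseteq Y_m\subseteq\Omega_m(1/6)$ and $Y_m$ is homotopy equivalent to a finite complex of dimension at most $\beta^2m^2/2$.
\end{proposition}

\begin{proof}
On $\Sigma$ consider
\[
F_m(x)=E(x)+\beta\,\Phi\big(m(x+\eps\one)\big),\qquad E(x)=\sum_v(x_v+\eps)\log(x_v+\eps)+\ell(x),
\]
where $\ell$ is a generic linear function. Since $-\log N\le\sum x_v\log x_v\le0$, we can take $\eps>0$ and $\ell$ so small that $E\ge-\log N-1$ on $\Sigma$ and $F_m<1$ on $K$, for all the given $m$. Choose a common non-critical value $b\in(1,2)$ and put $Y_m=\{F_m\le b\}$. These sets contain $K$ and decrease in $m$. On $Y_m$ we have
\[
\Phi(mx)\le\Phi(m(x+\eps\one))\le(\log N+3)/\beta=1/6 .
\]

Let $y=m(x+\eps\one)$ and $D=\diag(\sqrt{y_v})$. The Hessian of $F_m$ is
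\[
mD^{-1}\big(I+\beta m\,D\Phi''(y)D\big)D^{-1}.
\]
By Lemma \ref{lem:poisson}(a), $\|\beta mD\Phi''D\|^2\le\beta^2m^2/2$, so the Hessian has at most $\beta^2m^2/2$ negative eigenvalues. The constraints defining $\Sigma$ are linear, so the same number bounds every index. Now apply Lemma \ref{lem:morse}.
\end{proof}

\begin{proposition}\label{prop:extend}
Let $k\ge1$ and $m>1$, and suppose that $m\ge8$ and $m/\log m\ge144(k+4)$.
\begin{enumerate}
\item[(i)] There is a map $r\colon\Omega_m(1/3)\to P_kK$ with $r|_K\simeq\eta_k$.
\item[(ii)] If two maps from $\Omega_m(1/3)$ to a $k$-type are homotopic on $K$, then they are homotopic on $\Omega_m(1/6)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $m\ge720$. We work in the coordinates $y=mx$. For (i) choose $\tau\in(1/3,2/5)$, and for (ii) choose $\tau\in(1/6,1/5)$, such that $\tau$ is a regular value of $\Phi$ on every face of $m\Sigma$. Then Lemma \ref{lem:morse} applies to
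\[
M=\{y\in m\Sigma:\Phi(y)\le\tau\},\qquad f(y)=-\tfrac12\sum_vy_v^2-\sum_v\ell_vy_v,
\]
with generic coefficients $|\ell_v|\le1/m$. Let $H=\{y\in M:f(y)\le-a\}$, where $-a$ is a non-critical value and $m\log m<a<m\log m+1$. Then
\begin{equation}\label{eq:H}
\sum y_v^2>m\log m\ \text{ on }H,\qquad \sum y_v^2<3m\log m\ \text{ on }M\setminus H .
\end{equation}

\emph{Step 1: every critical point $y\in M\setminus H$ has index at least $k+2$.}

Let $S$ be the support of $y$. Write $\lambda_v=\partial_v\Phi\ge0$ and $\Phi_{uv}=\partial_u\partial_v\Phi$. Let $\mu\ge0$ be the multiplier of the constraint $\tau-\Phi\ge0$, with $\mu=0$ if this constraint is inactive. Criticality means that
\begin{equation}\label{eq:KKT}
\mu\lambda_v-y_v-\ell_v\quad\text{is constant on }S .
\end{equation}
The relevant Hessian is $Q=-I+\mu\Phi''$. By \eqref{eq:der} its diagonal entries are $-a_v$, where $a_v=1+\mu\lambda_v$. We claim that for each $v\in S$,
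\begin{equation}\label{eq:row}
\sum_{u\in S}y_u\min\big(1,(\mu\Phi_{uv}/a_v)^2\big)\le9\log m .
\end{equation}

By \eqref{eq:der}, $\lambda_v=\bar g_v$, where $g_v$ is the indicator of the event that $\xi\in K$ and $\xi\cup\{v\}\notin K$. If $\mu=0$ the claim is trivial. If $\lambda_v=0$, the last formula in \eqref{eq:der} gives $\Phi_{uv}=0$ for $u\in S$. In the remaining case $\Phi(y)=\tau$, and we put
\[
\kappa=\mu\lambda_v/a_v\in(0,1),\qquad t_u=\Phi_{uv}/\lambda_v .
\]
Then $\mu\Phi_{uv}/a_v=\kappa t_u$, and $\min(1,\kappa^2t^2)\le\kappa\min(t^2,|t|)$ for all $t$. By Lemma \ref{lem:poisson}(c), the sum in \eqref{eq:row} is at most $3\kappa\log(1/\lambda_v)$.

By Lemma \ref{lem:poisson}(b), $\sum y_u\lambda_u\ge\tau(1-\tau)>1/8$. So some $w\in S$ has $\lambda_w\ge1/(8m)$. By \eqref{eq:KKT},
\[
\mu\lambda_w\le\mu\lambda_v+m+1\le(m+1)a_v .
\]
Hence $\mu/a_v\le9m^2$, and $\kappa\le\min(1,9m^2\lambda_v)$. Since $\lambda\log(1/\lambda)$ increases on $(0,1/e)$, it follows that $\kappa\log(1/\lambda_v)\le\log(9m^2)\le3\log m$. This proves \eqref{eq:row}.

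Let $U=\{v\in S:y_v\le6\log m\}$ and $y(U)=\sum_{v\in U}y_v$. By \eqref{eq:H}, $y(U)\ge m/2$. For distinct $u,v\in U$ put
\[
e_{uv}=\mu\Phi_{uv}/\sqrt{a_ua_v},\qquad \theta_{uv}=\min(1,e_{uv}^2).
\]
The number $e_{uv}^2$ is at most the larger of $(\mu\Phi_{uv}/a_u)^2$ and $(\mu\Phi_{uv}/a_v)^2$. So \eqref{eq:row} gives $\sum_{u\ne v}y_uy_v\theta_{uv}\le18\,y(U)\log m$, where the sum is over ordered pairs.

Choose $R\subseteq U$ at random, including each $v$ independently with probability $\alpha y_v$, where $\alpha=1/(36\log m)$. Then
\[
\EE\Big[|R|-\sum_{u\ne v\in R}\theta_{uv}\Big]\ge\alpha\,y(U)(1-18\alpha\log m)\ge\frac m{144\log m}\ge k+4 .
\]
Fix an $R$ for which the bracket is at least $k+4$. Delete from it one vertex of each pair with $|e_{uv}|>1$, and call the rest $R'$. On $\RR^{R'}$ the form $Q$ is congruent to $-I+(e_{uv})_{u\ne v}$. It is therefore negative definite on a subspace of dimension at least
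\[
|R'|-\sum_{u\ne v\in R'}e_{uv}^2\ \ge\ |R|-\sum_{u\ne v\in R}\theta_{uv}\ \ge\ k+4 .
\]
This subspace is supported on $S$. Imposing $\sum dy_v=0$ and $d\Phi=0$ costs at most two dimensions, which completes Step 1. Thus, up to homotopy, $M$ is obtained from $H$ by attaching cells of dimension at least $k+2$.

\emph{Step 2: a map $\rho\colon H\to K$.}

For $y\in H$ the set $A=\{v:y_v>\log m\}$ is non-empty by \eqref{eq:H}. It has fewer than $m/\log m$ elements, each missing from $\xi_y$ with probability less than $1/m$. Hence
\[
\PP(A\subseteq\xi_y)\ge1-1/\log m\ge4/5>\tau .
\]
If $A$ were not a simplex, we would have $\Phi(y)>\tau$. So $A\in K$, and normalizing the vector with coordinates $\max(y_v-\log m,0)$ defines a continuous map $\rho\colon H\to K$.

\emph{Proof of (i).} By Step 1, $\eta_k\rho$ extends to $M$, which contains $m\Omega_m(1/3)$. Let $r$ be the resulting map on $\Omega_m(1/3)$. If $x$ lies in the $k$-skeleton of $K$ and $y=mx$, then $\sum y_v^2\ge m^2/(k+1)>3m\log m$, so $y\in H$. Moreover, $\rho(y)$ lies in the smallest simplex containing $x$. Hence $r\simeq\eta_k$ on the $k$-skeleton, and therefore on $K$.

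\emph{Proof of (ii).} Let $y\in H$, and let $y'$ lie on the segment from $y$ to $m\rho(y)$. Then $y'_v\le y_v$ for $v\notin A$. By monotonicity and independence,
\[
\Phi(y')\le\PP(\xi_y\cup A\notin K)=\PP(\xi_y\notin K\mid A\subseteq\xi_y)\le\tfrac54\tau<\tfrac13 .
\]
So $H$ deforms into $mK$ within $m\Omega_m(1/3)$, and the two maps are homotopic on $H$. By Step 1 they are homotopic on $M$, which contains $m\Omega_m(1/6)$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $X$ be a non-contractible space, let $N=\ct(X)$, and let $k\ge1$.
\begin{enumerate}
\item[(a)] The map $\eta_k\colon X\to P_kX$ factors up to homotopy through a finite complex of dimension at most $Ck^2\log^2(k+1)\log^2N$.
\item[(b)] $\cat(\eta_k)\le Ck\log^2(k+1)\log^2N$.
\end{enumerate}
\end{theorem}

\begin{proof}
Replace $X$ by a complex $K$ with $N$ vertices. The number $m(k)=10^5k\log(k+1)$ satisfies the hypothesis of Proposition \ref{prop:extend}. The factorization in (a) is
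\[
K\subseteq Y_{m(k)}\subseteq\Omega_{m(k)}(1/3)\xrightarrow{\ r\ }P_kK .
\]

For (b) we may assume that $k=2^J$, because $\eta_k$ factors through $\eta_{k'}$ for $k'\ge k$. For $0\le j\le J$ put $m_j=m(2^j)$ and $d_j=\beta^2m_j^2/2$. Take the nested spaces $Y_{m_j}$ and the maps $r_j\colon\Omega_{m_j}(1/3)\to P_{2^j}K$, and let $\gamma_j$ be the category of $r_j|_{Y_{m_j}}$. Then $\gamma_0\le d_0+1$.

The projection $\pi\colon P_{2^{j+1}}K\to P_{2^j}K$ has $2^j$-connected homotopy fibre. The maps $\pi r_{j+1}$ and $r_j$ are both defined on $\Omega_{m_{j+1}}(1/3)$ and are homotopic on $K$. By Proposition \ref{prop:extend}(ii) they are homotopic on $Y_{m_{j+1}}$, which is contained in $Y_{m_j}$. Lemma \ref{lem:mix} now gives
\begin{equation}\label{eq:tower}
\gamma_{j+1}\le\gamma_j+d_{j+1}/2^j .
\end{equation}
Summing, we get $\cat(\eta_k)\le\gamma_J\le C\beta^2\sum_{j\le J}2^j(j+1)^2$, and (b) follows.
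\end{proof}

\begin{theorem}\label{thm:weighted}
Let $R$ be a commutative ring and let $k\ge1$.
\begin{enumerate}
\item[(a)] Let $u_1,\dots,u_n\in H^*(X;R)$ have degrees between $1$ and $k$, and suppose that $u_1\cdots u_n\ne0$. Put $W=\sum\swgt(u_i)$. Then
\[
\ct(X)\ge\exp\Big(\frac{c\sqrt{W/k}}{\log(k+1)}\Big).
\]
\item[(b)] If a non-zero class of degree $D>0$ is obtained from classes of degree at most $k$ by products and cohomology operations, then
\[
\ct(X)\ge\exp\Big(\frac{c\sqrt D}{k\log(k+1)}\Big).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
The class in (b) lies in the image of $\eta_k^*$, so (b) follows from Theorem \ref{thm:main}(a).

For (a) it suffices to show that $W<\cat(\eta_k)$. Suppose not, and replace $X$ by a finite complex. After subdivision, $X$ is a union of subcomplexes $A_1,\dots,A_n$ with $\cat(\eta_k|_{A_i})\le\swgt(u_i)$. By Lemma \ref{lem:mix} with $d=r=k$, the inclusion of the $k$-skeleton of $A_i$ into $X$ also has category at most $\swgt(u_i)$. So $u_i$ vanishes on this skeleton. Its degree is at most $k$, so it vanishes on $A_i$. It follows that $u_1\cdots u_n=0$, a contradiction.
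\end{proof}

The next estimate makes no assumption on degrees. It combines Theorem \ref{thm:main} with the removal of large simplices used in \cite{AM,GMP1,GMP2}.

\begin{theorem}\label{thm:cubic}
If $n=\cat(X)\ge2$, then $\ct(X)\ge c\,n^3/\log^4n$.
\end{theorem}

\begin{proof}
Let $K\simeq X$ have $N=\ct(X)\ge3$ vertices, and let $s\ge1$ and $1\le k\le N$ be integers. Choose a maximal family of pairwise disjoint simplices with more than $s$ vertices. There are at most $N/s$ of them. The remaining vertices span a full subcomplex $K'$ of dimension less than $s$.

The union of the open stars of the vertices of a full subcomplex deformation retracts to that subcomplex. Hence, by Lemma \ref{lem:mix} and Theorem \ref{thm:main}(b),
\[
n\le\frac Ns+\cat(K'\hookrightarrow K)\le\frac Ns+\frac sk+Ck\log^4N .
\]
Taking $k=\lceil N^{1/3}\log^{-8/3}N\rceil$ and $s=\lceil\sqrt{Nk}\,\rceil$ gives $n^3\le CN\log^4N$. If $N\le n^3$, then $\log N\le3\log n$ and the claim follows. If $N>n^3$, it is immediate.
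\end{proof}

\begin{example}\label{ex:join}
The dependence on $k$ in Theorem \ref{thm:main}(a) cannot be less than linear. Let $n=2^j$. By \cite{FHMNV}, $\RR P^n$ has a triangulation with at most $2^{10\sqrt{n+1}}$ vertices. The join $K$ of $r$ copies of it has $N\le r\,2^{10\sqrt{n+1}}$ vertices, and it is homotopy equivalent to the $(r-1)$-fold suspension of $(\RR P^n)^{\wedge r}$.

Let $w$ generate $H^1(\RR P^n;\ZZ_2)$. The suspension of $w^{\otimes r}$ has degree $k=2r-1$. The operation $Sq^{2^{j-1}r}\cdots Sq^{2r}Sq^r$ takes it to the suspension of $(w^n)^{\otimes r}$, which is non-zero. So $\eta_k$ does not factor through dimension less than $rn$, and $rn\ge ck\log^2(N/r)$.
\end{example}

\section{Applications}\label{sec:applications}

\subsection{Products of spheres}

Let $X$ be a product of $n$ spheres of dimensions between $1$ and $k$. Theorem \ref{thm:weighted}(a) gives
\[
\ct(X)\ge\exp\big(c\sqrt{n/k}\,/\log(k+1)\big).
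\]
This is superpolynomial in $\dim X$ for $k\le n^{1-\eps}$. The bound stated in \cite{FHMNV} requires $k=O(\sqrt{\log n})$.

\subsection{Classical Lie groups}

Here we apply Theorem \ref{thm:weighted}(b) with coefficients in $\ZZ_p$, where the prime $p$ grows with the rank.

\begin{theorem}\label{thm:Lie}
Let $G$ be $SO(n)$, $Sp(n)$, or the quotient of $SU(n)$ by a central subgroup. For large $n$,
\[
\log\ct(G)\ge n\exp\big(-C\sqrt{\log n}\,\log\log n\big)=n^{1-o(1)}.
\]
\end{theorem}

\begin{proof}
Let $t=\lceil\sqrt{\log n}\,\rceil$ and $z=(n-1)^{1/t}$. For large $n$ the interval $[z/2,z]$ contains more primes than $n$ has prime divisors. Choose an odd prime $p$ in this interval with $p\nmid n$. Note that $p>t$.

The ring $H^*(G;\ZZ_p)$ is an exterior algebra. Among its generators are classes $x_j$ of degree $2j+1$, for all odd $j\le n-2$. The Steenrod powers act by
\[
P^ax_i=\binom ia\,x_{i+a(p-1)}
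\]
as long as the indices stay in this range \cite{BS}. For the quotients of $SU(n)$ we use here that the covering map is a mod $p$ cohomology isomorphism.

We claim that if $j\le n-2$ is odd and its digits in base $p$ have sum less than $p$, then $x_j$ lies in the image of $\eta_{2p}^*$. This is clear for $j<p$. Otherwise let $j=\sum j_sp^s$, choose $s\ge1$ with $j_s>0$, and put $i=j-p^s+p^{s-1}$. Then $i<j$ is odd and has the same digit sum as $j$. By Lucas's theorem,
\[
P^{p^{s-1}}x_i=(j_{s-1}+1)\,x_j ,
\]
and $0<j_{s-1}+1<p$. The claim follows by induction.

There are at least $(p/t)^t$ numbers $j<p^t\le n-1$ all of whose digits are at most $(p-1)/t$. At least a third of them are odd. This gives $L\ge(n-1)/(3(2t)^t)$ distinct generators in the image of $\eta_{2p}^*$. Their product is non-zero and has degree at least $L^2$. By Theorem \ref{thm:weighted}(b), $\log\ct(G)\ge cL/(p\log p)$. Since $p\le e^{\sqrt{\log n}}$, the result follows.
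\end{proof}

\subsection{Complex projective spaces and lens spaces}

Let $L^{2n-1}(p)$ be the quotient of $S^{2n-1}\subset\CC^n$ by the $p$-th roots of unity acting as scalars.

\begin{theorem}\label{thm:upper}
For $n,p\ge2$,
\begin{align*}
e^{c\sqrt n}&\le\ct(\CC P^{n-1})\le\Delta(\CC P^{n-1})\le e^{C\sqrt n},\\
e^{c\sqrt n}&\le\ct(L^{2n-1}(p))\le\Delta(L^{2n-1}(p))\le p^{C\sqrt n}.
\end{align*}
\end{theorem}

The lower bounds are in \cite{FHMNV}. They also follow from Theorem \ref{thm:weighted} with $k=2$. For the upper bounds we need a set system with an exchange property, as in the treatment of $\RR P^n$ in \cite{AAK,FPP}. The idea of obtaining such systems from cographs is due to \cite{FHMNV}. We include a proof of the version we use. Write $t(A)=\sum_{a\in A}t_a$.

\begin{lemma}\label{lem:family}
There is a family $\FF$ of at most $2^{10\sqrt n}$ non-empty subsets of $[n]$, each of size at most $4\sqrt n$, which contains all singletons, and there are numbers $b_A$ for $A\in\FF$, with the following property. At every point of the polyhedron
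\[
\{t\in\RR^n:t(A)\le b_A\text{ for all }A\in\FF\},
\]
the sets with $t(A)=b_A$ pairwise intersect and have linearly independent indicator vectors.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be the graph with one vertex. Let $\Gamma_{j+1}$ be the disjoint union of two copies of the join of two copies of $\Gamma_j$. Then $\Gamma_j$ has $4^j$ vertices and no induced path on four vertices. Its cliques and independent sets have size at most $2^j$. The numbers $c_j$ of cliques and $i_j$ of independent sets, counting the empty set, satisfy $c_{j+1}\le2c_j^2$ and $i_{j+1}\le4i_j^2$. Hence $c_ji_j\le2^{5\cdot2^j}$.

Take the least $j$ with $4^j\ge n$ and an induced subgraph of $\Gamma_j$ on $n$ vertices. Let $\FF$ consist of the non-empty unions $Q\cup I$ of a clique and an independent set, either of which may be empty. The size bounds hold because $2^j<2\sqrt n$. The family is closed under taking non-empty subsets.

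We claim that if $A=Q\cup I$ and $B=Q'\cup I'$ are disjoint members, then one of them can be enlarged within $\FF$ by an element of the other. This is clear if $Q$ or $I'$ is empty. Otherwise choose $b\in I'$ with the most neighbours in $Q$. If $b$ is adjacent to all of $Q$, add it to $A$. If not, take $a\in Q$ not adjacent to $b$. Suppose that $a$ has a neighbour $b'\in I'$. By the choice of $b$, some $a'\in Q$ is adjacent to $b$ but not to $b'$. Then $b,a',a,b'$ is an induced path, which is impossible. So $a$ can be added to $I'$.

Now let all $b_A=1$, and suppose that two disjoint sets give equality at a point $t$ of the polyhedron. Their subsets on which $t$ is positive are non-empty and also give equality. Enlarging one of these subsets by an element of the other violates a constraint. So for disjoint $A$ and $B$ the corresponding linear system is infeasible. By Farkas's lemma it remains infeasible under small changes of the right-hand sides. A small generic change also gives the linear independence.
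\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We measure arguments in $\RR/\ZZ$. For projective space let $G=\RR/\ZZ$ and $q=100$. For the lens space let $G=\frac1p\ZZ/\ZZ$ and $q=100p$. We construct a regular CW structure on $X=S^{2n-1}/G$ whose dual is a small simplicial complex.

\emph{The cells.} Write $z^A=\prod_{a\in A}z_a$, and let
\[
S=\Big\{z\in\CC^n:\max_{A\in\FF}e^{-b_A}|z^A|=1\Big\}.
\]
Radial projection identifies $S$ equivariantly with $S^{2n-1}$. Lemma \ref{lem:family} applies at every point of $S$: take $t_a=\log|z_a|$, with a very negative number in place of $\log0$.

For $A\subseteq[n]$ let $T_A=(\RR/\ZZ)^A/G$, with the flat quotient metric $d$. Its universal cover $E_A$ is $\RR^A/\RR\one$ if $G$ is the circle, and $\RR^A$ otherwise. For $A\in\FF$ let $\Lambda_A\subset T_A$ be the image of the grid $(\frac1q\ZZ/\ZZ)^A$. Give each $\gamma\in\Lambda_A$ a generic weight $\omega_{A,\gamma}\in(0,q^{-2})$. Let $W_{A,\gamma}\subseteq T_A$ be the set where $\gamma$ minimizes $d(\cdot,\gamma)^2+\omega_{A,\gamma}$ over $\Lambda_A$.

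Each point of $W_{A,\gamma}$ has a representative within $1/q$ of a fixed representative of $\gamma$ in every coordinate. Otherwise, moving one coordinate of $\gamma$ by $1/q$ would decrease $d^2$ by more than $q^{-2}$. In particular, $W_{A,\gamma}$ lifts homeomorphically to a convex polytope in $E_A$. The sets
\[
M_{A,\gamma}=\big\{[z]\in S/G:\ |z^A|=e^{b_A},\ (\arg z_a)_{a\in A}\in W_{A,\gamma}\big\}
\]
cover $X$. There are at most $2^{10\sqrt n}q^{4\sqrt n}$ of them.

\emph{Intersections are balls.} Let $\sigma$ be a non-empty set of labels $(A,\gamma)$ whose cells have a non-empty intersection $M_\sigma$. The sets $A$ occurring in $\sigma$ pairwise intersect. Let $J$ be their union, and let $W_\sigma\subseteq T_J$ be the set of points that project into $W_{A,\gamma}$ for all $(A,\gamma)\in\sigma$.

We show that $W_\sigma$ is a convex polytope. Take representatives $\phi^0,\phi\in(\RR/\ZZ)^J$ of two of its points. On each occurring set $A$, the difference $\phi-\phi^0$ is within $2/q$ of a constant $g_A\in G$. Because the sets intersect, any two of these constants differ by at most $4/q$. If $G$ is finite, they are therefore equal. In both cases the orbit of $\phi$ has a representative within $6/q$ of $\phi^0$ in every coordinate.

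Fix a lift of $\phi^0$ to $E_J$. By the choice of $q$, the cube of radius $6/q$ about it embeds in $T_J$, and its projection to $E_A$ meets only one lift of $W_{A,\gamma}$. Thus $W_\sigma$ is identified with the intersection of the preimages in $E_J$ of these convex lifts. That intersection lies in the cube, by the same estimate.

On $M_\sigma$ the coordinates $z_a$ with $a\in J$ do not vanish. The vector $t=(\log|z_a|)_{a\in J}$ ranges over the polytope $F_\sigma$ given by $t(A)=b_A$ for the occurring sets and $t(B)\le b_B$ for all $B\in\FF$ contained in $J$. This polytope is compact because $\FF$ contains the singletons. For given $t$, the remaining coordinates $z'\in\CC^{[n]\setminus J}$ are subject only to
\[
\max_{B\in\FF,\ B\not\subseteq J}\Big(e^{t(B\cap J)-b_B}\,|z'^{\,B\setminus J}|\Big)^{1/|B\setminus J|}\le1 .
\]
The left side is continuous in $(t,z')$, homogeneous of degree one in $z'$, and positive for $z'\ne0$. Choosing a section of $(\RR/\ZZ)^J\to T_J$ over $W_\sigma$, we obtain
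\[
M_\sigma\cong F_\sigma\times W_\sigma\times D^{2(n-|J|)},
\]
which is a closed ball.

\emph{Boundaries.} By the linear independence in Lemma \ref{lem:family}, $t$ lies on the relative boundary of $F_\sigma$ exactly when a further set $B\subseteq J$ gives equality. The point $z'$ lies on the boundary of its disc exactly when a set $B\not\subseteq J$ gives equality.

Ties between points of the same $\Lambda_A$ are affine equations on $E_J$. List the tied points for each $A$ and equate consecutive ones. The constant terms of these equations can be varied independently by changing the weights. So, for generic weights, the equations that hold at a point have independent linear parts. It follows that a point of $W_\sigma$ is on its relative boundary exactly when it projects into a further cell $W_{A,\gamma'}$, with $A$ an occurring set.

Thus $\partial M_\sigma$ is the union of the sets $M_{\sigma'}$ with $\sigma'\supsetneq\sigma$. The balls $M_\sigma$ therefore form a regular CW structure on $X$. Its face poset is opposite to the face poset of the nerve of the cover $\{M_{A,\gamma}\}$. A regular CW complex is homeomorphic to the order complex of its face poset \cite{Bj}, which here is the barycentric subdivision of the nerve. So the nerve triangulates $X$, and it has at most $2^{10\sqrt n}q^{4\sqrt n}$ vertices.
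\end{proof}

\subsection{Flag complexes}

A complex is \emph{flag} if every set of pairwise adjacent vertices is a simplex. For such complexes the dependence on $k$ is linear, and the category is polylogarithmic in the number of vertices.

\begin{theorem}\label{thm:flag}
Let $K$ be a connected flag complex with $N\ge2$ vertices. Then $\eta_k$ factors up to homotopy through dimension $Ck\log^2N$ for every $k\ge1$, and $\cat(K)\le C\log^3N$.
\end{theorem}

\begin{proof}
Let $A$ be the adjacency matrix of the complement of the graph of $K$. Following Motzkin and Straus \cite{MS}, consider $\Psi(x)=x^TAx$, whose zero set in $\Sigma$ is $K$. We repeat Section \ref{sec:estimates} with $m\Psi(x)$ in place of $\Phi(mx)$.

In Proposition \ref{prop:small} the Hessian is now congruent to $I+2\beta mDAD$, where $D=\diag(\sqrt{x_v+\eps})$. On $Y_m$ we have
\[
\|2\beta mDAD\|^2=4\beta^2m^2\,\Psi(x+\eps\one)\le\beta^2m .
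\]
So $Y_m$ has the homotopy type of a complex of dimension at most $\beta^2m$.

Next we check Proposition \ref{prop:extend} for $m=2k+6$. Take $\tau$ in the same ranges as before, and $0<a<1/(24mN^2)$. Let
\[
f=\Psi-\eps\sum x_v^2+\ell,\qquad M=\{f\le\tau/m\},\qquad H=\{f\le a\},
\]
where $\eps>0$ and the generic linear function $\ell$ are sufficiently small, and both levels are non-critical.

At a critical point $x\in M\setminus H$ we have $a/2\le\Psi\le1/(2m)$. On the support $S$ of $x$, the numbers $(Ax)_v$ differ by amounts that tend to zero with $\eps$ and $\ell$, and their $x$-weighted mean is $\Psi$. Hence $0<(Ax)_v\le2\Psi$ on $S$. Every $v\in S$ therefore has a non-neighbour $u\in S$, and $x_v\le(Ax)_u\le2\Psi$.

Repeatedly choose a vertex of $S$ and discard it together with its non-neighbours. Each step removes mass at most $4\Psi$. The chosen vertices form a simplex $\sigma$ with at least $1/(4\Psi)\ge m/2$ vertices. On $\RR^\sigma$ the Hessian of $f$ is $-2\eps I$, so the index is at least $m/2-1=k+2$.

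On $H$ we have $\Psi\le2a$, so the vertices with $x_v>1/(2N)$ are pairwise adjacent. Normalizing the vector with coordinates $\max(x_v-1/(2N),0)$ gives a map $\rho\colon H\to K$. We have $K\subseteq H$, and $\rho|_K$ is homotopic to the identity. Every point $x'$ on the segment from $x$ to $\rho(x)$ satisfies $x'\le2Nx$ coordinatewise, so $m\Psi(x')\le8mN^2a<1/3$. Parts (i) and (ii) follow as before.

This proves the factorization. In \eqref{eq:tower} we may now take $d_j=\beta^2(2^{j+1}+6)$, so $\cat(\eta_{2^J})\le C(J+1)\log^2N$. Choose $J$ with $N\le2^J<2N$. Since $\dim K<2^J$, Lemma \ref{lem:mix} gives $\cat(K)\le\cat(\eta_{2^J})$.
\end{proof}

\subsection{Final remarks}

The constants in Section \ref{sec:estimates} are large, and in low dimensions the estimates of \cite{GMP1,GMP2} remain stronger.

By Example \ref{ex:join} and Theorem \ref{thm:main}, the optimal coefficient of $\log^2N$ in the factorization theorem lies between $ck$ and $Ck^2\log^2(k+1)$. We do not know its order of growth. Nor do we know whether $\cat(X)$, or even the cup-length of $X$, is bounded by a power of $\log\ct(X)$ for all spaces. The example of $\RR P^n$ shows that the power would have to be at least $2$.

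\end{document}
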